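\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rmk}[teo]{Remark}
\newtheorem{ex}[teo]{Example}
\numberwithin{equation}{section}

\title[Classification of Unstable Parabolic Bundles]{Duality for Non-Reductive Quotients and the Classification of Unstable Parabolic Bundles}
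\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all indecomposable parabolic bundles on a smooth projective curve, stable or not, when one of the flags is complete. In every genus, rank and degree, they are parameterized without repetition by algebraic families over the strata of a single smooth projective variety, the fixed locus of the scaling action on a moduli space of parabolic Higgs bundles. No condition is placed on Harder--Narasimhan filtrations or on unipotent automorphisms. The proof combines a duality theorem for non-reductive quotients, valid without flatness of the inertia, with a wall-crossing which leads from unstable bundles to stable Higgs bundles.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A main purpose of non-reductive Geometric Invariant Theory (GIT) is to classify the unstable objects which reductive GIT discards. For bundles on a curve it has produced many quasi-projective moduli spaces, each containing some of the unstable bundles. We ask what the complete classification looks like. For parabolic bundles with one complete flag, we prove that all the indecomposable bundles of a given numerical type, taken over all Harder--Narasimhan types and all automorphism groups, can be reassembled into one smooth projective variety.

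\subsection{Background and Previous Work}

\subsubsection{Moduli Spaces of Unstable Bundles}

Quotients by graded unipotent groups were constructed by B\'erczi--Doran--Hawes--Kirwan \cite{BDHK}; see also \cite{HHJ}. Cooper and Modin \cite{CM} have given an intrinsic version for algebraic stacks with an action of $\Theta=[\mathbb A^1/\Gm]$, assuming that the inertia relative to the center is flat. They deduce the existence of quasi-projective coarse moduli spaces of unstable principal bundles under the following conditions: the Harder--Narasimhan type is fixed, the Levi bundle is stable, the unipotent automorphism groups of the bundle and of its associated graded bundle have the same fixed dimension, and certain extensions do not split. Earlier constructions for vector bundles, such as \cite{Jackson,HJ}, also fix the Harder--Narasimhan type and some stabilizer dimensions, and require stable graded pieces.

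By Rosenlicht's theorem, any bounded set of bundles can be cut into finitely many pieces with quasi-projective quotients. This says nothing about what the pieces add up to. The model answer is Atiyah's theorem \cite{Atiyah}: on an elliptic curve, the indecomposable bundles of given rank and degree are parameterized by the curve itself. In that case all indecomposable bundles are semistable. In higher genus they are not, and their automorphism groups jump along Brill--Noether loci.

\subsubsection{Counting Indecomposable Bundles}

A numerical answer is known. Following the work of Kac \cite{Kac80} and Crawley-Boevey--Van den Bergh \cite{CBV} on quivers, Schiffmann \cite{Schiffmann} proved that the number of geometrically indecomposable bundles of coprime rank and degree over $\mathbb F_q$ equals, up to a power of $q$, the number of stable Higgs bundles. Parabolic and motivic counterparts are due to Dobrovolska--Ginzburg--Travkin \cite{DGT}, Mellit \cite{Mellit} and Fedorov--Soibelman--Soibelman \cite{FSS}.

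These results concern point counts, or classes in a localized and completed Grothendieck ring. They do not produce a classification. Indeed, Borisov \cite{Borisov} showed that the class of the affine line cannot be cancelled in the Grothendieck ring of varieties, and that varieties with the same class need not be piecewise isomorphic. For quivers, the passage from the count to the geometry is the subject of Kac's cell decomposition conjecture \cite{Kac83}.

\subsection{Main Results}

Let $C$ be a smooth connected projective curve of genus $g\ge0$ over an algebraically closed field $k$ of characteristic $0$, with distinct marked points $p_1,\dots,p_m$. A \emph{parabolic bundle} is a vector bundle with a flag at each marked point. Its \emph{type} $\alpha$ records the rank, the degree and the dimensions of the graded pieces of the flags. We call $\alpha$ \emph{thin} if $m\ge1$ and the graded pieces at $p_1$ have dimension at most $1$, that is, if the flag at $p_1$ is complete.

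Choose parabolic weights which are generic for $\alpha$ (Section \ref{sec:parabolic}); for thin types they always exist. Let $M(\alpha)$ be the moduli space of stable strongly parabolic Higgs bundles of type $\alpha$, and let
$$F(\alpha):=M(\alpha)^{\Gm}$$
be the fixed locus for the scaling of the Higgs field. This is a smooth projective variety, usually disconnected. The stable parabolic bundles, with zero Higgs field, form an open and closed subvariety of it.

\subsubsection{Statement of the Main Result}

\begin{teo}[Classification of Indecomposable Parabolic Bundles]\label{thm:main}
Let $\alpha$ be a thin type. There exist a finite partition $F(\alpha)=F_1\sqcup\dots\sqcup F_s$ into locally closed subvarieties and an algebraic family $\mathcal E$ of parabolic bundles over each $F_i$, with the following properties.
\begin{enumerate}
\item For every field $K\supset k$, the map $x\mapsto\mathcal E_x$ is a bijection from $F(\alpha)(K)$ to the set of isomorphism classes of geometrically indecomposable parabolic bundles of type $\alpha$ on $C_K$.
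\item If $x\in F(\alpha)(k)$ is a stable bundle $E$ with zero Higgs field, then $\mathcal E_x\cong E$.
\item For every $x\in F(\alpha)(k)$, the bundle $\mathcal E_x$ and the Higgs bundle $x$ have the same determinant.
\end{enumerate}
\end{teo}

Thus the unstable indecomposable bundles are classified by the components of $F(\alpha)$ with non-zero Higgs field. By the Krull--Schmidt theorem, all parabolic bundles of thin type are classified by a countable disjoint union of smooth projective varieties (Corollary \ref{cor:all}).

\begin{rmk}
The bijection cannot in general come from a morphism defined on the moduli stack. That stack is irreducible, so when stable bundles exist they specialize to every unstable bundle, although their moduli space is already complete. The partition and the families depend on choices. The variety does not, up to piecewise isomorphism: any parameterization of the indecomposable bundles without repetition is piecewise isomorphic to $F(\alpha)$ (Corollary \ref{cor:unique}).
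\end{rmk}

\subsubsection{Duality for Non-Reductive Quotients}

Our substitute for flatness of the inertia is the next result. For a stack $\mathcal X$, write $\Iso(\mathcal X)$ for the set of isomorphism classes of $k$-points. A map between such sets is \emph{constructible} if its graph is. We call a stack of finite type \emph{triangular} if it is equipped with a morphism to $B\Gm^n$ such that $\Aut(x)\to\Gm^n$ has unipotent kernel for every geometric point $x$. We denote the image of $\Aut(x)$ by $\tau(x)$.

\begin{teo}[Duality]\label{thm:duality}
Let $W$ be a vector bundle over a triangular stack $\mathcal B$. There is a constructible bijection $\Iso(W)\to\Iso(W^\vee)$ over $\Iso(\mathcal B)$ which preserves $\tau$.
\end{teo}

For example, a representation of a connected solvable group and its dual have piecewise isomorphic orbit spaces. The unipotent stabilizers may jump arbitrarily, and the invariants need not be finitely generated. The classical antecedents are Pyasetskii's bijection when there are finitely many orbits \cite{Pyasetskii}, and the equality of the numbers of orbits over finite fields, which Kac used to reverse arrows in a quiver \cite{Kac80}.

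\subsubsection{Wall-Crossing from Bundles to Higgs Bundles}

The second ingredient does not use thinness. It applies in particular to ordinary vector bundles of coprime rank and degree. Let $\Ind(\alpha)$ be the set of isomorphism classes of indecomposable parabolic bundles of type $\alpha$. Let $\Iso_1(\mathcal X)\subset\Iso(\mathcal X)$ consist of the points whose automorphism groups have one-dimensional maximal tori.

\begin{teo}[Wall-Crossing]\label{thm:walls}
Let $\alpha$ be any type, and assume that the weights are generic for $\alpha$. There are stacks $\mathcal B_1,\dots,\mathcal B_l$ of finite type, vector bundles $W_j$ over $\mathcal B_j$, and constructible bijections
$$\Ind(\alpha)\cong\Iso_1(W_1),\qquad \Iso_1(W_j^\vee)\cong\Iso_1(W_{j+1})\quad(j<l),\qquad \Iso_1(W_l^\vee)\cong F(\alpha)(k).$$
\end{teo}

\subsubsection{Outline of the Proof of the Main Theorem}

Both bundles and points of $F(\alpha)$ are examples of graded Higgs bundles, or \emph{Hodge bundles}. On Hodge bundles we define slope functions $\nu_t$, for $t>0$, such that shifting the grading by one changes the slope by one. In place of the semistable objects, we consider all indecomposable objects whose Harder--Narasimhan slopes lie in a fixed half-open interval of length one. For small $t$ these are the indecomposable bundles, and for large $t$ they are the points of $F(\alpha)$ (Proposition \ref{prop:ends}).

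When a Harder--Narasimhan factor reaches one end of the interval, we shift it to the other end. This reverses its position in the filtration, and by Serre duality it replaces a space of extensions by the dual space (Proposition \ref{prop:crossing}). This proves Theorem \ref{thm:walls}. For thin types the stacks $\mathcal B_j$ are triangular, so Theorem \ref{thm:duality} supplies the missing bijections. Triangularity also turns the resulting constructible bijection into algebraic families.

The shift of a destabilizing subobject is taken from Simpson's iterated modifications of bundles with connection \cite{Simpson10}, which follow Langton's method. There the connection determines the new extension class. Here no connection is present, and the interval condition makes each step reversible. Dual extension spaces also appear at walls in Thaddeus's study of parabolic Higgs bundles \cite{Thaddeus}.

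\subsection{Further Directions}

We do not prove Theorem \ref{thm:main} for ordinary vector bundles, or for other structure groups. For coprime rank and degree, Theorem \ref{thm:walls} reduces the existence of a constructible bijection to a duality statement over the stacks $\mathcal B_j$. Without a complete flag these stacks have general linear groups in their stabilizers, and non-neutral residual gerbes. One is then led to compare, for instance, the generalized Severi--Brauer varieties of a division algebra with those of its opposite, and we do not know that these are piecewise isomorphic. For non-coprime rank and degree and $g\ge2$, families as in Theorem \ref{thm:main} do not exist even generically \cite{Ramanan}.

\subsection{Notation and Conventions}

\begin{enumerate}
\item Stacks are algebraic and locally of finite type over $k$, with affine diagonal. Varieties are reduced and of finite type, and may be reducible or empty.
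\item A vector bundle is identified with its total space.
\item A property holds \emph{piecewise} if it holds on each member of a finite partition into reduced locally closed substacks.
\item A parabolic bundle or Hodge bundle is \emph{indecomposable} if it is non-zero and is not a direct sum of two non-zero objects. Equivalently, the scalars form a maximal torus of its automorphism group.
\end{enumerate}

\section{Preliminaries}

This section collects standard facts about constructible sets, parabolic bundles and Hodge bundles.

\subsection{Constructible Bijections}

A subset of $\Iso(\mathcal X)$ is \emph{constructible} if it is the image of $\Iso(\mathcal Y)$ under a morphism from a stack $\mathcal Y$ of finite type. It is \emph{bounded} if it lies in a constructible subset. By Chevalley's theorem, the constructible subsets are the finite unions of locally closed substacks of finite type. They are closed under finite unions, differences, products and images. Hence inverses and composites of constructible bijections are constructible.

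We use three further facts.
\begin{enumerate}
\item A non-empty reduced stack of finite type has a non-empty open substack which is a gerbe over an integral variety \cite[Th\'eor\`eme 11.5]{LMB}. Subbundles and morphisms defined on the generic fiber of this gerbe extend over a non-empty open subset of the variety.
\item An injective dominant morphism of integral varieties is birational, as $k$ has characteristic $0$. By Noetherian induction, a constructible bijection between varieties is a piecewise isomorphism.
\item A constructible bijection remains a bijection over any algebraically closed extension of $k$. The loci where it fails to be defined, single-valued, injective or surjective are constructible and have no $k$-points.
\end{enumerate}

\subsection{Parabolic Bundles}\label{sec:parabolic}

Let $D=p_1+\dots+p_m$ and fix positive integers $n_1,\dots,n_m$. A parabolic bundle $E$ consists of a vector bundle $\overline E$ on $C$ and flags
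$$\overline E_{p_j}=E_{j,1}\supseteq E_{j,2}\supseteq\dots\supseteq E_{j,n_j+1}=0.$$
Morphisms preserve the flags. Parabolic bundles are the vector bundles on the root stack $\mathcal C$ of $C$ with order $n_j$ at $p_j$ \cite{Borne}. Let $\omega$ be the canonical bundle of $\mathcal C$. A morphism $A\to B\otimes\omega$ is a morphism $\overline A\to\overline B\otimes\omega_C(D)$ whose residue at $p_j$ sends $A_{j,l}$ into $B_{j,l+1}$. Serre duality on $\mathcal C$ gives $\Ext^1(B,A)^\vee\cong\Hom(A,B\otimes\omega)$; see also \cite{Yokogawa95}.

Given rational weights $0\le\zeta_{j,1}<\dots<\zeta_{j,n_j}<1$, put
$$\deg E:=\deg\overline E+\sum_{j,l}\zeta_{j,l}\dim(E_{j,l}/E_{j,l+1}),\qquad\mu(E):=\deg E/\rk E.$$
The degree is additive, and it strictly increases along a generic isomorphism which is not an isomorphism. So there are Harder--Narasimhan filtrations. Parabolic bundles of bounded rank whose Harder--Narasimhan slopes lie in a bounded interval form a bounded set.

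The weights are \emph{generic} for $\alpha$ if $\mu(\beta)\neq\mu(\alpha)$ whenever $\alpha=\beta+\gamma$ with $\beta$ and $\gamma$ types of positive rank. If $\alpha$ is thin, each difference $\mu(\beta)-\mu(\alpha)$ is a non-constant affine function of the $\zeta_{1,l}$. The zero sets form a locally finite collection of hyperplanes, so generic weights exist.

\begin{lem}\label{lem:gap}
Let $\kappa:=2g+2m$. If $\mu_{\min}(A)>\mu_{\max}(B)+\kappa$, then $\Hom(A,B\otimes\omega)=0$ and $\Ext^1(B,A)=0$.
\end{lem}

\begin{proof}
The parabolic slope exceeds the ordinary slope by a number in $[0,m]$. Hence $\mu_{\min}(\overline A)>\mu_{\max}(\overline B)+2g+m>\mu_{\max}(\overline B\otimes\omega_C(D))$. This gives the first vanishing, and the second is its Serre dual.
\end{proof}

\subsection{Hodge Bundles}

\begin{defi}
A \emph{Hodge bundle} $V$ is a collection of parabolic bundles $V_i$, for $i\in\Z$ and almost all zero, with morphisms $\theta:V_i\to V_{i-1}\otimes\omega$. The \emph{levels} of $V$ are the integers $i$ with $V_i\ne0$. The type, rank, slope and determinant of $V$ are those of $\bigoplus_iV_i$. The \emph{shift} $V\langle n\rangle$ is defined by $V\langle n\rangle_i=V_{i-n}$.
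\end{defi}

By a \emph{subobject} of $V$ we mean a collection of subbundles preserved by $\theta$, and by a \emph{quotient} we mean the quotient by a subobject. The piece of lowest level is a subobject, and the piece of highest level is a quotient. A parabolic bundle is regarded as a Hodge bundle concentrated in level $0$.

For Hodge bundles $A$ and $B$, consider the complex on $\mathcal C$ in degrees $0$ and $1$
$$\mathcal K(A,B):\quad\bigoplus_i\mathcal Hom(A_i,B_i)\longrightarrow\bigoplus_i\mathcal Hom(A_i,B_{i-1}\otimes\omega),\qquad f\mapsto\theta f-f\theta.$$
Its first hypercohomology group $\Ext^1(A,B)$ classifies extensions $0\to B\to V\to A\to0$ of Hodge bundles, as one sees by choosing local splittings (compare \cite{GK}).

\begin{lem}\label{lem:serre}
There is an isomorphism $\Ext^1(A,B)^\vee\cong\Ext^1(B\langle1\rangle,A)$, natural in $A$ and $B$. For a family of pairs $(A,B)$ over a stack of finite type, the two spaces piecewise form dual vector bundles.
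\end{lem}

\begin{proof}
The complex $\mathcal K(A,B)^\vee\otimes\omega$, placed in degrees $0$ and $1$, is
$$\bigoplus_i\mathcal Hom(B_{i-1},A_i)\longrightarrow\bigoplus_i\mathcal Hom(B_i,A_i\otimes\omega).$$
Up to the sign of the differential, this is $\mathcal K(B\langle1\rangle,A)$. Now apply Serre duality. In a family, the higher direct images are piecewise locally free and compatible with base change, and relative Serre duality applies.
\end{proof}

\subsection{The Fixed Locus}

A Higgs bundle is a parabolic bundle $E$ with a morphism $\theta:E\to E\otimes\omega$. A Higgs bundle or Hodge bundle is \emph{stable} if each proper non-zero subobject has smaller slope $\mu$.

\begin{teo}\label{thm:higgs}
Assume that the weights are generic for $\alpha$.
\begin{enumerate}
\item The stable Higgs bundles of type $\alpha$ have a smooth equidimensional quasi-projective moduli space $M(\alpha)$. Its Hitchin map is proper, and it has a symplectic form of weight one for the scaling action.
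\item The fixed locus $F(\alpha)$ is smooth and projective. Forgetting the grading identifies the stable Hodge bundles of type $\alpha$, up to isomorphism and shift, with $F(\alpha)(k)$.
\end{enumerate}
\end{teo}

\begin{proof}
For (1) see \cite{Yokogawa93,Yokogawa95,Thaddeus}. The fixed locus of a torus on a smooth variety is smooth, and $F(\alpha)$ is closed in the zero fiber of the Hitchin map. The fixed points are the stable Higgs bundles which admit a Hodge grading \cite[Theorem 8]{Simpson90}.

A stable Hodge bundle is stable as a Higgs bundle. Indeed, the maximal destabilizing Higgs subbundle is unique, hence graded, and semistability implies stability by genericity. Finally, the homogeneous components of an isomorphism of Higgs bundles between two stable Hodge bundles are morphisms of Higgs bundles. A non-zero component is an isomorphism by stability, so the two Hodge bundles differ by a shift.
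\end{proof}

\section{Duality for Triangular Stacks}

In this section we prove Theorem \ref{thm:duality}. For a point $x$ of a triangular stack, let $U(x)$ be the kernel of $\Aut(x)\to\Gm^n$. It is unipotent, hence connected. A stack of finite type which is representable over a triangular stack is again triangular.

\subsection{Piecewise Choices on Triangular Stacks}

We first show that the auxiliary choices in the proof can be made algebraically.

\begin{lem}\label{lem:neutral}
Let $\mathcal X$ be a triangular stack which is a gerbe over an integral variety with function field $K$. Then the generic fiber $\mathcal G$ is isomorphic to $BG$, where the $K$-group $G$ is an extension of a subgroup of $T:=\mathbb G_{m,K}^n$ by a unipotent group.
\end{lem}

\begin{proof}
It suffices to find a $K$-point of $\mathcal G$. Let $T'=\tau(x)$ for a geometric point $x$ of $\mathcal G$. This subgroup is defined over $K$, since $T$ is split. The $T$-torsor $\mathcal G'=\mathcal G\times_{BT}\Spec K$ over $\mathcal G$ is geometrically $[T/\Aut(x)]$. So $\mathcal G'$ is a gerbe with unipotent automorphism groups over a $T/T'$-torsor. As $T/T'$ is a split torus, this torsor has a $K$-point by Hilbert's Theorem 90.

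It remains to see that a gerbe over $K$ with unipotent automorphism groups has a $K$-point. We use induction on their dimension, the case of dimension $0$ being trivial. The centers of the automorphism groups form a non-trivial commutative unipotent $K$-group, which is a vector group $Z$. The rigidification by $Z$ has a $K$-point by induction. The fiber over that point is a gerbe banded by $Z$, and $H^2(K,Z)=0$.
\end{proof}

\begin{cor}\label{cor:choices}
Let $\mathcal X$ be a triangular stack.
\begin{enumerate}
\item Every vector bundle on $\mathcal X$ piecewise has a complete flag of subbundles.
\item Let $A\to\mathcal X$ be a torsor under a line bundle, such that $U(x)$ acts trivially on $A_x$ for all $x\in\mathcal X(k)$. Then $A$ piecewise has a section.
\item If $Y$ is a variety, every constructible map $Y(k)\to\Iso(\mathcal X)$ is piecewise induced by morphisms to $\mathcal X$.
\end{enumerate}
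\end{cor}

\begin{proof}
For (1) and (2), Noetherian induction and spreading out reduce us to a generic fiber $BG$ as in Lemma \ref{lem:neutral}. Let $U\subset G$ be the unipotent kernel. A non-zero representation of $G$ has non-zero $U$-invariants, and $G/U$ acts on them diagonalizably over $K$. So it contains an invariant line, and (1) follows by induction on the rank. In (2), the locus where $U(x)$ acts non-trivially is constructible and has no $k$-points. Hence $G$ acts on the affine line $A$ through the linearly reductive group $G/U$, and fixes a $K$-point.

For (3), we may assume that $Y$ is integral, and it suffices to treat a dense open subset. The graph contains a locally closed substack of $Y\times\mathcal X$ which is a gerbe over an integral variety $Y'$ dominating $Y$. The morphism $Y'\to Y$ is injective, hence birational. By Lemma \ref{lem:neutral} the gerbe has a section over a dense open subset.
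\end{proof}

\subsection{Interpolating Between a Bundle and its Dual}

Let $W$ be a vector bundle over a triangular stack $\mathcal B$. Theorem \ref{thm:duality} can be proved piecewise on $\mathcal B$. By Corollary \ref{cor:choices}(1) we may therefore fix a complete flag $0=W_0\subset W_1\subset\dots\subset W_d=W$. We dualize one step of the flag at a time. Set
$$\mathcal Y_j:=W/W_j\oplus W_j^\vee,\qquad\text{so that}\quad\mathcal Y_0=W\quad\text{and}\quad\mathcal Y_d=W^\vee.$$

Let $z=(b,\overline w,\xi)$ be a $k$-point of $\mathcal Y_j$, and let $w\in W_b$ lift $\overline w$. For $u\in U(z)$ we have $uw-w\in W_j$, and we put
$$\psi_z(u):=\langle\xi,uw-w\rangle.$$
Since $U(z)$ fixes $\xi$, this is independent of $w$ and defines a homomorphism $\psi_z:U(z)\to\mathbb G_a$.

\begin{defi}
The point $z$ is \emph{admissible} if $\psi_z=0$, or equivalently if $\langle\xi,Xw\rangle=0$ for all $X\in\operatorname{Lie}U(z)$. We write $Z_j\subset\Iso(\mathcal Y_j)$ for the set of admissible points.
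\end{defi}

The complement of $Z_j$ is the image of the stack of triples $(z,w,u)$ with $\psi_z(u)\ne0$. So $Z_j$ is constructible. Also $Z_0=\Iso(W)$ and $Z_d=\Iso(W^\vee)$.

Fix $j\ge1$, and let $\ell:=W_j/W_{j-1}$ and $\mathcal T:=W/W_j\oplus W_{j-1}^\vee$. The projections
$$\mathcal Y_{j-1}\longrightarrow\mathcal T\longleftarrow\mathcal Y_j$$
are torsors under $\ell$ and $\ell^\vee$ respectively. Let $z=(b,\overline w,\xi)$ be a $k$-point of $\mathcal T$, and let $A$ and $A'$ be the two fibers. Thus $A$ is the affine line of lifts of $\overline w$ to $W/W_{j-1}$, and $A'$ is the affine line of extensions of $\xi$ to $W_j$. The elements of $\Iso(\mathcal Y_{j-1})$ and $\Iso(\mathcal Y_j)$ over $z$ are the orbits of $\Aut(z)$ on $A$ and $A'$.

\begin{lem}\label{lem:step}
In this situation the following statements hold.
\begin{enumerate}
\item The line $A$ contains an admissible point if and only if $A'$ does.
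\item Suppose that $U(z)$ acts non-trivially on $A$ or on $A'$. Then the admissible points of each line form at most one orbit of $\Aut(z)$, and $\tau$ takes the value $\tau(z)$ on them.
\item Suppose that $U(z)$ acts trivially on both lines. Then either all points of both lines are admissible, or none are.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathfrak u=\operatorname{Lie}U(z)$. As $U(z)$ acts trivially on $\ell$, it acts on $A$ and $A'$ by translations. Let $c:\mathfrak u\to\ell$ and $c':\mathfrak u\to\ell^\vee$ be the derivatives of these actions. For $x\in A$ and $y\in A'$, define a linear form on $\mathfrak u$ by
$$\Phi_{x,y}(X):=\langle y,Xw\rangle,$$
where $w\in W$ lifts $x$. This makes sense because $Xw\in W_j$. It does not depend on the lift, because $\langle y,Xw'\rangle=-\langle X\xi,w'\rangle=0$ for $w'\in W_{j-1}$. Using $XW_j\subset W_{j-1}$, we find for $v\in\ell$ and $v'\in\ell^\vee$ that
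\begin{equation}\label{eq:phi}
\Phi_{x+v,\,y+v'}(X)=\Phi_{x,y}(X)+\langle v',c(X)\rangle-\langle c'(X),v\rangle.
\end{equation}

The Lie algebra of $U(x)$ is $\ker c$. So $x$ is admissible if and only if $\Phi_{x,y}$ vanishes on $\ker c$, for one and hence every $y$. A linear form vanishes on $\ker c$ exactly when it is of the form $\langle v',c(\cdot)\rangle$. By \eqref{eq:phi}, the point $x$ is therefore admissible if and only if $\Phi_{x,y}=0$ for some $y$. In the same way, $y$ is admissible if and only if $\Phi_{x,y}=0$ for some $x$. This proves (1). If $c=c'=0$, then $\Phi_{x,y}$ is independent of $x$ and $y$, which proves (3).

For (2), assume that $c\ne0$; the other case is symmetric. Then $U(z)$ is transitive on $A$. Hence $\Aut(z)=U(z)\cdot\Aut(x)$ and $\tau(x)=\tau(z)$ for all $x\in A$. If $c'\ne0$, the same applies to $A'$. If $c'=0$, then by \eqref{eq:phi} the form $\Phi_{x,y}$ is independent of $x$ and depends injectively on $y$. So there is at most one admissible point $y$. It is fixed by $\Aut(z)$, whence $\tau(y)=\tau(z)$.
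\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
It suffices to construct, for each $j$, a constructible bijection $Z_{j-1}\to Z_j$ over $\Iso(\mathcal T)$ which preserves $\tau$. By Lemma \ref{lem:step}(1) the two sets have the same image in $\Iso(\mathcal T)$. Divide this image into the two constructible subsets corresponding to cases (2) and (3) of the lemma.

Over the first subset, both $Z_{j-1}$ and $Z_j$ map bijectively to $\Iso(\mathcal T)$, preserving $\tau$. This gives the bijection there.

Over the second subset every point is admissible. By Corollary \ref{cor:choices}(2), we can partition this subset so that both torsors have sections, and thereby identify them with $\ell$ and $\ell^\vee$. Send $0$ to $0$, and send a non-zero $v\in\ell$ to the unique $v'\in\ell^\vee$ with $\langle v',v\rangle=1$. This is an isomorphism of stacks over $\mathcal T$ on the zero section, and also on its complement. It therefore induces a constructible bijection which preserves $\tau$.
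\end{proof}

\section{Proof of the Main Result}

In this section we prove Theorems \ref{thm:walls} and \ref{thm:main}. Fix a type $\alpha$ of rank $r\ge1$ and weights which are generic for it. Thinness is assumed only in Section \ref{sec:end}.

\subsection{A Family of Slope Functions}

For a non-zero Hodge bundle $V$ and a real number $t>0$, set
$$h(V):=\frac{\sum_ii\rk V_i}{\rk V},\qquad\nu_t(V):=t\bigl(\mu(V)-\mu(\alpha)\bigr)-h(V).$$
The function $\rk\cdot\,\nu_t$ is additive, and it strictly increases along a generic isomorphism which is not an isomorphism. It is bounded above on the subobjects of a given Hodge bundle. By the usual argument, every Hodge bundle has a unique Harder--Narasimhan filtration for $\nu_t$. The largest slope in this filtration is the maximum of $\nu_t$ on non-zero subobjects, and the smallest is the minimum of $\nu_t$ on non-zero quotients. Since
\begin{equation}\label{eq:shift}
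\nu_t(V\langle1\rangle)=\nu_t(V)-1,
\end{equation}
shifting preserves $\nu_t$-semistability.

Fix an irrational number $a\in(0,1)$.

\begin{defi}
Let $I_t^+$ (resp.\ $I_t^-$) be the set of isomorphism classes of indecomposable Hodge bundles of type $\alpha$ all of whose Harder--Narasimhan slopes for $\nu_t$ lie in $(a-1,a]$ (resp.\ in $[a-1,a)$).
\end{defi}

\subsection{Boundedness}

Indecomposable Hodge bundles of a given type do not form a bounded set, even up to shift. The condition on slopes repairs this, uniformly in $t$.

\begin{lem}\label{lem:bounded}
Let $t>0$ and $V\in I_t^+\cup I_t^-$. Then the Harder--Narasimhan slopes of all the parabolic bundles $V_i$ lie within $r\kappa$ of $\mu(\alpha)$, and the levels of $V$ lie in $[-r,r]$.
\end{lem}

\begin{proof}
For the first assertion it suffices to show that consecutive Harder--Narasimhan slopes of the parabolic bundle $\bigoplus_iV_i$ differ by at most $\kappa$. Suppose there is a larger gap. Let $A_i\subset V_i$ be the part of the Harder--Narasimhan filtration with slopes above the gap, and let $B_i=V_i/A_i$. By Lemma \ref{lem:gap} we have $\theta(A_i)\subset A_{i-1}\otimes\omega$, and there are splittings $V_i\cong A_i\oplus B_i$. Thus $A$ is a subobject of $V$ with quotient $B$, and both are non-zero.

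Let $i$ be the lowest level of $A$ and $j$ the highest level of $B$. Then $A_i$, placed in level $i$, is a subobject of $V$, and $B_j$, placed in level $j$, is a quotient of $V$. The condition on slopes gives
$$1>\nu_t(A_i)-\nu_t(B_j)=t\bigl(\mu(A_i)-\mu(B_j)\bigr)+j-i>j-i.$$
Hence $j\le i$. For every $n$, either $B_n$ or $A_{n-1}$ is therefore zero, so the component $B_n\to A_{n-1}\otimes\omega$ of $\theta$ vanishes. This gives $V\cong A\oplus B$, a contradiction.

The levels of an indecomposable Hodge bundle are consecutive integers, since a missing level would split it. There are at most $r$ of them, and $h(V)=-\nu_t(V)$ lies in $(-1,1)$. This proves the second assertion.
\end{proof}

In particular $I_t^+$ and $I_t^-$ are bounded. They are also constructible. Indeed, by Grothendieck's boundedness lemma, the subobjects of members of a bounded set form a bounded set once their degrees are bounded below. So within a constructible set of Hodge bundles, inequalities on Harder--Narasimhan slopes and decomposability are constructible conditions.

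\subsection{The Two Extreme Chambers}

Fix an integer $q>0$ such that $q\mu(E)\in\Z$ for all non-zero parabolic bundles $E$ of rank at most $r$.

\begin{prop}\label{prop:ends}
The following statements hold.
\begin{enumerate}
\item If $tr\kappa<\min(a,1-a)$, then $I_t^+=I_t^-=\Ind(\alpha)$.
\item If $t>q(r+1)$, then $I_t^+=I_t^-$ is the set of stable Hodge bundles $V$ of type $\alpha$ with $-h(V)\in(a-1,a)$. Forgetting the grading is a constructible bijection from this set to $F(\alpha)(k)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $V\in I_t^\pm$ have lowest level $i$ and highest level $j$. We have $\nu_t(V_i)\le a$ and $\nu_t(V_j)\ge a-1$. By Lemma \ref{lem:bounded},
$$-i\le a+tr\kappa<1,\qquad j\le1-a+tr\kappa<1.$$
So $i=j=0$, and $V$ is an indecomposable parabolic bundle. Conversely, by Lemma \ref{lem:gap}, consecutive Harder--Narasimhan slopes of an indecomposable parabolic bundle differ by at most $\kappa$. Its slopes for $\nu_t$ therefore lie in $[-tr\kappa,tr\kappa]\subset(a-1,a)$.

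(2) Let $V$ be of type $\alpha$ with levels in $[-r,r]$, and let $A$ be a proper non-zero subobject. By genericity $|\mu(A)-\mu(\alpha)|\ge1/q$. Hence $\nu_t(A)>1$ if $\mu(A)>\mu(\alpha)$, and $\nu_t(A)<-1$ otherwise.

If $V\in I_t^\pm$, the first case is excluded, so $V$ is stable. Moreover $-h(V)=\nu_t(V)$ is rational, so it lies in $(a-1,a)$. Conversely, let $V$ be stable with $-h(V)\in(a-1,a)$. It is indecomposable, so its levels lie in $[-r,r]$. All proper non-zero subobjects then satisfy $\nu_t(A)<-1<\nu_t(V)$. Thus $V$ is $\nu_t$-semistable with slope in $(a-1,a)$.

Every stable Hodge bundle has exactly one shift with $-h\in(a-1,a)$. The last assertion follows from Theorem \ref{thm:higgs}; the bijection is constructible because it is induced by a morphism to $M(\alpha)$.
\end{proof}

\subsection{Walls and Chambers}

Let $\Sigma$ be the set of pairs $(\mu(A)-\mu(\alpha),h(A))$, where $A$ runs over the non-zero Hodge bundles of rank at most $r$ with levels in $[-r-1,r]$. For $(e,h)\in\Sigma$ we have $e\in\frac1q\Z$, and $h$ lies in a finite set of rational numbers. Call $t>0$ a \emph{wall} if $te-h=a$ for some $(e,h)\in\Sigma$, and call such a pair \emph{critical} at $t$. As $a$ is irrational, a critical pair has $e\ne0$ and $t=(a+h)/e$. Hence each compact subinterval of $(0,\infty)$ contains finitely many walls. A \emph{chamber} is a component of the complement of the walls.

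\begin{lem}\label{lem:chambers}
On each chamber the sets $I_t^+$ and $I_t^-$ are equal and independent of $t$. If $t_0$ is a wall, the sets belonging to the two adjacent chambers are $I_{t_0}^+$ and $I_{t_0}^-$, in some order.
\end{lem}

\begin{proof}
By Lemma \ref{lem:bounded} we need only consider indecomposable $V$ with levels in $[-r,r]$. By \eqref{eq:shift}, such a $V$ lies in $I_t^+$ if and only if
$$\nu_t(A)-a\le0\qquad\text{and}\qquad\nu_t(B\langle-1\rangle)-a>0$$
for all non-zero subobjects $A$ and quotients $B$. For $I_t^-$, the first inequality is strict and the second is weak. Each of the left-hand sides has the form $te-h-a$ with $(e,h)\in\Sigma$. These functions do not vanish on a chamber, which proves the first assertion.

Suppose that $(e,h)$ and $(e',h')$ are critical at $t_0$. Then $(a+h)e'=(a+h')e$, so $e=e'$ because $a$ is irrational. Thus all the functions which vanish at $t_0$ are negative on one adjacent chamber and positive on the other. The remaining functions keep their signs. The first chamber gives $I_{t_0}^+$, and the second gives $I_{t_0}^-$.
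\end{proof}

\subsection{Crossing a Wall}

Fix $t>0$. By a \emph{wall pair} we mean a pair $(S,Q)$ of Hodge bundles, possibly zero, whose types add up to $\alpha$, such that all Harder--Narasimhan slopes of $S$ for $\nu_t$ equal $a$ and all those of $Q$ lie in $(a-1,a)$.

\begin{prop}\label{prop:crossing}
There is a stack $\mathcal B$ of finite type, which is a finite disjoint union of locally closed substacks of the stack of pairs of Hodge bundles and consists of wall pairs, such that the following hold.
\begin{enumerate}
\item The spaces $\Ext^1(Q,S)$ form a vector bundle $W$ over $\mathcal B$, and the spaces $\Ext^1(S\langle1\rangle,Q)$ form its dual.
\item Taking the middle term of an extension gives constructible bijections
$$\Iso_1(W)\longrightarrow I_t^+\qquad\text{and}\qquad\Iso_1(W^\vee)\longrightarrow I_t^-.$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be a Hodge bundle of type $\alpha$ with slopes in $(a-1,a]$. The part of slope $a$ in its Harder--Narasimhan filtration gives a canonical exact sequence
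\begin{equation}\label{eq:plus}
0\longrightarrow S\longrightarrow V\longrightarrow Q\longrightarrow0
\end{equation}
in which $(S,Q)$ is a wall pair. Conversely, for any wall pair and any such extension, the Harder--Narasimhan filtration of $V$ is obtained by pulling back that of $Q$, preceded by $S$. So the isomorphism classes of such $V$ correspond to the isomorphism classes of triples $(S,Q,\eta)$, with $(S,Q)$ a wall pair and $\eta\in\Ext^1(Q,S)$. The homomorphism $\Aut(V)\to\Aut(S,Q,\eta)$ is surjective, and its kernel is the vector group $\Hom(Q,S)$. Hence $V$ is indecomposable if and only if $\Aut(S,Q,\eta)$ has one-dimensional maximal tori.

Now let $V'$ have slopes in $[a-1,a)$. Write its Harder--Narasimhan quotient of slope $a-1$, which may be zero, as $S\langle1\rangle$. By \eqref{eq:shift} we obtain a canonical exact sequence
\begin{equation}\label{eq:minus}
0\longrightarrow Q\longrightarrow V'\longrightarrow S\langle1\rangle\longrightarrow0
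\end{equation}
in which $(S,Q)$ is again a wall pair. As before, every wall pair and every class $\eta'\in\Ext^1(S\langle1\rangle,Q)$ occur, isomorphism classes of $V'$ correspond to those of $(S,Q,\eta')$, and $V'$ is indecomposable if and only if $\Aut(S,Q,\eta')$ has one-dimensional maximal tori.

The wall pairs arising from $I_t^+\cup I_t^-$ form a bounded set. Indeed, the middle terms are bounded by Lemma \ref{lem:bounded}, the condition $\nu_t(S)=a$ leaves finitely many possibilities for $\deg S$, and Grothendieck's lemma applies. Choose a constructible set of wall pairs containing them. By Lemma \ref{lem:serre} it has a partition into locally closed substacks on which (1) holds, and we let $\mathcal B$ be their disjoint union.

The first two paragraphs give the bijections in (2). The stack of exact sequences \eqref{eq:plus} with $(S,Q)$ in $\mathcal B$ is of finite type, and it maps both to $W$ and to the stack of Hodge bundles. The graph of the first bijection is the part of its image which lies over $I_t^+$, so it is constructible. The same argument applies to \eqref{eq:minus}.
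\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walls}]
Choose $t'<t''$ which are not walls and satisfy the hypotheses of parts (1) and (2) of Proposition \ref{prop:ends} respectively. There are finitely many walls between them. Apply Lemma \ref{lem:chambers} and Proposition \ref{prop:crossing} at each wall, in increasing order. Take $W_j=W$ if the chamber below the wall gives $I^+$, and $W_j=W^\vee$ otherwise.
\end{proof}

\subsection{Completing the Proof of the Main Theorem}\label{sec:end}

From now on $\alpha$ is thin.

\begin{lem}\label{lem:thin}
Every finite type open substack of the stack of parabolic bundles of type $\alpha$ is triangular. So is the stack $\mathcal B$ of Proposition \ref{prop:crossing}.
\end{lem}

\begin{proof}
The $r$ non-zero graded pieces of the flag at $p_1$ are lines, and they define a morphism to $B\Gm^r$. An automorphism acting trivially on these lines is unipotent on the fiber at $p_1$. Its characteristic polynomial is constant on $C$, so it is unipotent everywhere. For the second assertion, the morphism $(S,Q)\mapsto\bigoplus_i(S_i\oplus Q_i)$ from $\mathcal B$ to the stack of parabolic bundles of type $\alpha$ is representable.
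\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:thin}, Theorem \ref{thm:duality} applies to each bundle $W_j$ constructed in the proof of Theorem \ref{thm:walls}. In a triangular stack the maximal tori of $\Aut(x)$ have dimension $\dim\tau(x)$. So we obtain constructible bijections $\Iso_1(W_j)\to\Iso_1(W_j^\vee)$ over $\Iso(\mathcal B_j)$. Together with Theorem \ref{thm:walls}, they compose to a constructible bijection
$$\phi:F(\alpha)(k)\longrightarrow\Ind(\alpha).$$
The set $\Ind(\alpha)$ is bounded. By Lemma \ref{lem:thin} and Corollary \ref{cor:choices}(3), the map $\phi$ is induced by families $\mathcal E$ over the members of a finite partition of $F(\alpha)$.

Each wall-crossing keeps the pair $(S,Q)$ fixed and replaces an extension \eqref{eq:plus} by an extension \eqref{eq:minus}, or conversely. This preserves the determinant, which proves (3). A stable parabolic bundle is $\nu_t$-semistable of slope $0$ for every $t$. It has $S=0$ at every wall and is never changed, which proves (2).

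Statement (1) holds for algebraically closed fields, because $\phi$ is constructible and geometric indecomposability is a constructible condition on every substack of finite type. Let $K$ be arbitrary. Injectivity follows from the case of $\overline K$. Given a geometrically indecomposable $E$ on $C_K$, there is a unique $x\in F(\alpha)(\overline K)$ with $\mathcal E_x\cong E_{\overline K}$. By uniqueness $x$ is Galois invariant, so $x\in F(\alpha)(K)$. The isomorphisms form a non-empty open subset of the affine space $\Hom(\mathcal E_x,E)$ over $K$. As $K$ is infinite, this open subset has a $K$-point.
\end{proof}

\section{Consequences and an Example}

\subsection{All Parabolic Bundles of Thin Type}

For each thin type $\beta$ choose generic weights, and define $F(\beta)$ using them.

\begin{cor}\label{cor:all}
Let $\alpha$ be thin. The isomorphism classes of all parabolic bundles of type $\alpha$ are parameterized without repetition by algebraic families over the strata of
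$$\bigsqcup_{\{\beta_1,\dots,\beta_s\}}F(\beta_1)\times\dots\times F(\beta_s),$$
where the union runs over the sets of types of positive rank with sum $\alpha$. Each term is a smooth projective variety and has finitely many strata.
\end{cor}

\begin{proof}
By the Krull--Schmidt theorem, a parabolic bundle is a direct sum of indecomposable ones, which are unique up to isomorphism and order. Each non-zero graded piece at $p_1$ belongs to exactly one summand. So the types of the summands are thin and pairwise distinct. Apply Theorem \ref{thm:main} to each of them and take direct sums.
\end{proof}

\subsection{Uniqueness and Comparison with the Counting Formulas}

\begin{cor}\label{cor:unique}
Let $\alpha$ be thin, and let $Y$ be a variety carrying a family of indecomposable parabolic bundles of type $\alpha$ in which each isomorphism class occurs exactly once. Then, for every choice of generic weights:
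\begin{enumerate}
\item $Y$ is piecewise isomorphic to $F(\alpha)$. In particular $[Y]=[F(\alpha)]$ in the Grothendieck ring of varieties, without localization or completion.
\item $M(\alpha)$ is piecewise isomorphic to $Y\times\mathbb A^N$, where $2N=\dim M(\alpha)$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:main} gives a constructible bijection between the varieties $Y$ and $F(\alpha)$, which proves (1). The Hitchin map is proper, so every point of $M(\alpha)$ has a limit when the Higgs field is scaled to zero. By \cite{BB}, the attracting set of each component of $F(\alpha)$ is a Zariski locally trivial bundle of affine spaces over that component. At a fixed point, the symplectic form pairs the tangent vectors of weights $n$ and $1-n$. So these affine spaces have dimension $N$, and (2) follows from (1).
\end{proof}

Part (2) is the geometric form of the relation between indecomposable bundles and Higgs bundles recalled in the introduction. Part (1) says that the affine factor can be cancelled.

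\subsection{Bundles of Rank Two}

The smallest case shows how the spaces obtained by fixing stabilizer dimensions fit together.

\begin{ex}
Let $r=2$ and $a<1/2$. An unstable indecomposable bundle is a non-split extension $0\to A\to E\to B\to0$ of parabolic line bundles with $e:=\mu(A)-\mu(\alpha)>0$. Fix the types of $A$ and $B$. Over each pair $(A,B)$, the isomorphism classes form the projective space of lines in $\Ext^1(B,A)$. Its dimension jumps with the dimension $\delta$ of the unipotent automorphism group $\Hom(B,A)$. Each value of $\delta$ gives a projective bundle over a Brill--Noether stratum. These are the parabolic analogs of the rank two moduli spaces of \cite{Jackson,CM}.

The bundle $E$ is changed at exactly one wall, $t=a/e$, where $(S,Q)=(A,B)$. It is replaced by a Hodge bundle with $A$ in level $1$, $B$ in level $0$ and a non-zero map $\theta:A\to B\otimes\omega$. So each projective bundle is replaced by its dual. The new object is determined by $\overline A$ and the divisor of zeros of $\theta$. The dual projective bundles, for all values of $\delta$ together, therefore fill out the product of a Picard variety and a symmetric power of $C$. This product is one component of $F(\alpha)$.
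\end{ex}

In higher rank a bundle may be changed at many walls. The objects $S$ and $Q$ then have unipotent automorphisms of their own, which act on the extension spaces with stabilizers of varying dimension. This is where the full strength of Theorem \ref{thm:duality} is used.

\end{document}
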